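# Self-Similarity and Intermittency Exponents of a Smooth Random Dynamo

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distribution of the magnetic-field strength in the kinematic small-scale dynamo is studied analytically for a family of smooth, three-dimensional, strongly stretching random flows in a periodic box. Diffusion is treated exactly. We prove that the field divided by its rms value converges to a unique, statistically stationary random mode, at an exponential rate that is uniform in the diffusivity. Intermittency increases for a time logarithmic in the magnetic Prandtl number and then saturates. The saturated normalized moments scale as powers of the Prandtl number. Their exponents are found for every order $p>1$, by a formula that becomes exact as the stretching becomes strong. The strong-field tail of the probability-density function (PDF) follows, and it is not lognormal. For these flows, this proves the self-similarity seen in simulations and the power law conjectured from them, and corrects the shape used to fit them.

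---

A random flow of conducting fluid amplifies a weak magnetic field by stretching it. When the magnetic Prandtl number $\mathrm{Pr_m}=\nu/\eta$ is large, as in interstellar and intracluster plasmas, the flow is smooth on the scale of the field. The magnetic energy then collects in thin folds that occupy little of the volume. In this Letter, we determine how this concentration depends on time and on $\mathrm{Pr_m}$, for a class of flows in which every step can be proved.

During the growth stage, the field obeys

$$
\partial_t\mathbf B+\mathbf u\cdot\nabla\mathbf B=\mathbf B\cdot\nabla\mathbf u+\eta\Delta\mathbf B,\qquad \nabla\cdot\mathbf B=\nabla\cdot\mathbf u=0, \tag{1}
$$

in a periodic box of side $2\pi$. Angle brackets will denote volume averages in a single realization, $\mathbb E$ the ensemble average, and $\|\mathbf B\|_p=\langle B^p\rangle^{1/p}$. Intermittency is measured by the normalized moments $K_p=\langle B^p\rangle/B_{\rm rms}^p$, where $B_{\rm rms}=\|\mathbf B\|_2$.

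If the velocity is taken to be linear in space, the normalized moments grow without limit [1,2]. Schekochihin, Cowley, Maron, and McWilliams [3] found numerically that in a finite box they saturate, and that the PDF of $B/B_{\rm rms}$ becomes stationary. They fitted its tail by a lognormal and conjectured that $K_p$ is a power of $\mathrm{Pr_m}$. Their data were compatible with $K_4\sim\mathrm{Pr_m}^{0.3}$, but could neither confirm the power law nor single out the shape of the tail. Later simulations have also used lognormal fits [4]. Relations between nonuniform stretching and multifractal fields had been obtained earlier for maps and for diffusion-free flows [5].

Rigorous theory has recently settled the question of growth. Rowan [6] constructed a smooth random fast dynamo, and Coti Zelati, Sorella, and Villringer [7] constructed smooth time-periodic and steady ones. For a passive scalar in two dimensions, the normalized field is now known to have a unique stationary law, at fixed diffusivity and without a rate of convergence [8]. To our knowledge, neither the self-similarity of a random dynamo nor the scaling of its normalized moments has been derived from Eq. (1).

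Consider the following flows. Let $h$ and $g$ be real trigonometric polynomials of degree at most $N$, each with a nonzero first harmonic. The simplest choice is $h=g=\sin$. During the $n$th pulse, $n-1\le t\le n$,

$$
\mathbf u=A\,\chi(t-n+1)\,f_n(\mathbf x)\,\mathbf e_3,\qquad f_n=h(x_1+\theta_n)\,g(x_2+\varphi_n). \tag{2}
$$

The axes $(x_1,x_2,x_3)$ are $(x,y,z)$ for the first pulse, then $(y,z,x)$, then $(z,x,y)$, and so on cyclically. The function $\chi\ge0$ is smooth, has unit integral, and vanishes outside $[1/4,3/4]$. All phases are independent and uniformly distributed. This is a variant of the flow of Ref. [6], with a different profile and no ignorable direction.

The flow is statistically homogeneous and contains only finitely many Fourier modes. Since $\mathbf u\cdot\nabla\mathbf u=0$, it solves the Navier–Stokes equation forced in those modes. We set $\mathrm{Pr_m}=1/\eta$. The amplitude $A$ is large but *fixed* as $\eta\to0$. We observe the field at integer times $t\ge1$, in the axes of the next pulse. The seed may be any bounded solenoidal field with $\hat B_y(1,0,0)\ne0$.

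A nonrigorous argument suggests what to expect. Each pulse multiplies the field carried by a fluid element by about $A\,hg'$, and reduces its scale by a factor of order $A$. The resistive scale is reached after

$$
t_*=\frac{\ln\mathrm{Pr_m}}{2\ln A} \tag{3}
$$

pulses (cf. [3]). Older structure is erased, so $B$ should be a common amplitude times a product of $t_*$ local multipliers. The factor $g'$ of one pulse and the factor $h$ of the next depend on the same coordinate, with relative phase $\psi_n=\theta_{n+1}-\varphi_n$. We therefore define

$$
M_p(\psi)=\langle|h(x+\psi)g'(x)|^p\rangle,\qquad \lambda_p=\frac1p\,\overline{\ln M_p},\qquad Z(p)=p(\lambda_p-\lambda_2), \tag{4}
$$

where the bar is the average over $\psi$. The function $M_p$ is continuous and positive. The function $Z$ is strictly convex, because $Z''$ is an average of variances of the nonconstant quantity $\ln|hg'|$. It is positive for $p>2$.

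This argument ignores the bends of the folds and the cancellations between reversed fields. We shall prove that its conclusion is nevertheless correct.

**(I)** *There are constants $A_0,C,\sigma>0$, depending only on $h$ and $g$, with the following property. For $A\ge A_0$ and $0<\eta\le1/A$, there is a stationary ergodic sequence of continuous random fields $\mathbf F_t$, defined up to sign, such that for every seed, almost surely, for all large $t$,*

$$
B_{\rm rms}(t)\ge (A/C)^t,\qquad \min_\pm\Big\|\frac{\mathbf B(t)}{B_{\rm rms}(t)}\pm\mathbf F_t\Big\|_\infty\le (CA^{-\sigma})^t . \tag{5}
$$

In the next two statements, "with high probability" (w.h.p.) means that the probability tends to 1 as $\eta\to0$, at fixed $A$ and seed, *uniformly in $t$*.

**(II)** *Let $p>1$ and $\delta>0$. For every sufficiently large $A$, w.h.p.,*

$$
\big|\ln K_p(t)-Z(p)\min(t,t_*)\big|\le\delta t_* . \tag{6}
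$$

**(III)** *Let $p>1$, $\delta>0$, and $t\ge t_*$. Let $V$ be the fraction of the volume in which $B\ge B_{\rm rms}\,e^{Z'(p)t_*}$. For every sufficiently large $A$, w.h.p.,*

$$
\big|\ln V+[pZ'(p)-Z(p)]\,t_*\big|\le\delta t_* . \tag{7}
$$

By (I) and the ergodic theorem, the time-averaged PDF of $B/B_{\rm rms}$ converges to a profile that depends on neither the seed nor the realization. By (II), for $t\ge t_*$, w.h.p.,

$$
\mathrm{Pr_m}^{[Z(p)-\delta]/(2\ln A)}\le K_p\le \mathrm{Pr_m}^{[Z(p)+\delta]/(2\ln A)} . \tag{8}
$$

Letting $t\to\infty$ shows that the mode $\mathbf F_t$ itself obeys Eq. (8).

We begin the proof by solving Eq. (1) over one pulse. Put $\mathbf b_n=A^{-n}(A^{1/2}B_1,B_2,A^{1/2}B_3)$ at time $n$. Then $|\mathbf b_n|$ and $A^{-n}B$ differ by at most the factor $A^{1/2}$, which is immaterial in Eq. (6).

Let $\mathbf W$ be a Brownian motion with generator $\eta\Delta$, let $\mathbb E_W$ be the average over its paths, and put

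$$
f_W(\mathbf x)=\int_0^1\chi(1-t')f_n(\mathbf x+\mathbf W(t'))\,dt' .
$$

This is a trigonometric polynomial whose coefficients are no larger than those of $f_n$, and differ from them by $O(\eta^{1/2})$ in the root mean square. Within a pulse, the product of any two velocity-gradient matrices vanishes. The stochastic Cauchy (Feynman–Kac) formula [9] therefore gives $\mathbf b_n=S_n\mathbf b_{n-1}$, where

$$
(S_n\mathbf b)(x_2,x_3,x_1)=Q_n(\mathbf x)\,\mathbb E_W\big[J(\mathbf x)\,\mathbf b\big(\mathbf x+\mathbf W(1)-Af_W(\mathbf x)\mathbf e_3\big)\big], \tag{9}
$$

$$
J=\begin{pmatrix}0&A^{-1/2}&0\\ A^{-1/2}\partial_1f_W&\partial_2f_W&A^{-3/2}\\ A^{-1}&0&0\end{pmatrix},
$$

and $Q_n=1$.

We shall also need a *modified* evolution, with $Q_n=H(x_1+\theta_n)G(x_2+\varphi_n)$. Here $H$ and $G$ are real trigonometric polynomials such that $\alpha=Hh$ and $\beta=Gg'$ have nonzero first harmonics. The *physical* evolution has $H=G=1$. Up to Eq. (19) we treat both together, for large $A$ and $0\le\eta\le1/A$.

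Constants $C$ may change from line to line, but never depend on $A$, $\eta$, time, or the seed. Constants $C_A$ may depend on $A$ and the seed. The map in Eq. (9) preserves volume, so $\|S_n\mathbf b\|_p\le C\|\mathbf b\|_p$ for $1\le p\le\infty$.

Two standard facts about a trigonometric polynomial $P$ of one or two angles will be used. If its degree in each angle is at most $N$ and $c$ is any of its coefficients, then

$$
\langle|P|^{-\mu}\rangle\le C|c|^{-\mu},\qquad 0<\mu\le 1/(4N). \tag{10}
$$

For one angle, write $|P|=|c_0|\prod_j|e^{ix}-z_j|$, with at most $2N$ factors. Then $|c|\le|c_0|\prod_j(1+|z_j|)$ and $|e^{ix}-z|\ge(1+|z|)\,|\sin\frac12(x-\arg z)|$, and Hölder's inequality gives Eq. (10). For two angles, apply this twice.

If, moreover, $P$ is real and $c$ belongs to a harmonic that depends on $x_1$, then

$$
|\langle e^{iP}\rangle|\le C|c|^{-6\sigma},\qquad \sigma=1/(48N). \tag{11}
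$$

Indeed, by Eq. (10), the set where $|\partial_1P|\le|c|^{1/2}$ has measure at most $C|c|^{-6\sigma}$. On each line parallel to the $x_1$ axis, the rest consists of $O(N)$ intervals on which $\partial_1P$ is monotonic. Integration by parts shows that each contributes $O(|c|^{-1/2})$.

Our first estimate says that one pulse is nearly an operator of rank one. Rank-one limits of strong shears were exploited in Ref. [7] for the stretch–fold–shear dynamo [10]. Here the random phases allow an elementary choice of norm. Let $\varepsilon=A^{-\sigma}$ and

$$
\|\mathbf b\|^2=\sum_{\mathbf k}w(\mathbf k)|\hat{\mathbf b}(\mathbf k)|^2,\qquad
w=\begin{cases}(A|k_3|)^{-2\sigma},&k_3\ne0,\\ A^{2\sigma},&k_3=0,\ k_2\ne0,\\ 1,&k_3=k_2=0.\end{cases} \tag{12}
$$

Write $S_n=L_n+R_n$, where

$$
L_n\mathbf b=\langle\alpha(x_1+\theta_n)\,\mathbf e_2\cdot\mathbf b\rangle\,\mathbf v_n,\qquad \mathbf v_n=\beta(x_1+\varphi_n)\,\mathbf e_2 .
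$$

Both $\|L_n\mathbf b\|$ and $\|L_n\mathbf b\|_\infty$ are at most $C\|\mathbf b\|$. We claim that, for every fixed square-integrable $\mathbf b$,

$$
\mathbb E\|R_n\mathbf b\|^2\le C\varepsilon^2\|\mathbf b\|^2. \tag{13}
$$

Changing the phases conjugates $R_n$ by a translation, and translations preserve the norm. The phase average therefore removes cross terms between Fourier modes with different $(k_1,k_2)$. Modes with different $k_3$ have orthogonal images. It thus suffices to take a single mode of unit amplitude and wave vector $\mathbf k$. By Eq. (9), its image has wave vectors

$$
\mathbf k'=(k_2+m_2,\;k_3,\;k_1+m_1),
$$

where $\mathbf m$ labels the Fourier coefficients $c_{\mathbf m}$ of $Q_nJe^{-iAk_3f_W}$. There are three cases.

If $k_3=0$ and $k_2\ne0$, then $L_n\mathbf b=0$. Since $k_2'=0$, we have $w(\mathbf k')\le1=\varepsilon^2w(\mathbf k)$, as required.

If $k_3=k_2=0$, the part of the image with $k_3'\ne0$ has weight at most $\varepsilon^2$. The remaining part is the average of Eq. (9) over $x_1$. Like $L_n\mathbf b$, it vanishes unless $|k_1|\le C$. For such $k_1$, it equals $L_n\mathbf b+O(A^{-1/2}+\eta^{1/2})$, and this error is $O(\varepsilon)$.

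If $k_3\ne0$, then again $L_n\mathbf b=0$. Averaging over $W_3$ gives a factor $e^{-\eta k_3^2}$. By Jensen's inequality, we may then estimate the squared norm for each path $(W_1,W_2)$ separately. Put $\zeta=A|k_3|$, and suppose first that $|\hat f_W(1,1)|\ge\frac12|\hat f_n(1,1)|$. Equation (11) bounds the autocorrelation of $e^{-iAk_3f_W}$ at separation $y\mathbf e_1$ by $C|\zeta y|^{-6\sigma}$ for $|y|\le1$.

Integrate this autocorrelation against $r(1-r|y|)_+e^{ik_1y}$, with $r\ge1$. The Fourier transform of the triangle function is nonnegative, and exceeds $1/2$ on $[-r,r]$. The factor $Q_nJ$ has bounded coefficients and shifts wave numbers by bounded amounts. Hence

$$
\sum_{|k_1+m_1|\le r}|c_{\mathbf m}|^2\le C(r/\zeta)^{6\sigma}. \tag{14}
$$

Summing over dyadic $r\le\zeta$, and bounding the weight directly for $|k_3'|>\zeta$, we find that the modes with $k_3'\ne0$ contribute at most $C(A\zeta)^{-2\sigma}=C\varepsilon^2w(\mathbf k)$. The modes with $k_3'=0$ contribute at most $CA^{2\sigma}\zeta^{-6\sigma}$, which obeys the same bound because $\zeta\ge A$.

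The excluded paths have probability $O(\eta)$, by Chebyshev's inequality. They contribute at most

$$
C\eta A^{2\sigma}e^{-2\eta k_3^2}\le C\eta^{1-\sigma}A^{4\sigma}w(\mathbf k)\le C\varepsilon^2w(\mathbf k).
$$

This proves Eq. (13).

Our second estimate says that the large-scale field is rarely cancelled. It adapts Rowan's idea [6] of following a Fourier amplitude that depends polynomially on the phases. In the coefficient $\hat{\mathbf b}_n(1,0,0)$, the average over $x_3$ removes the displacement $Af_W\mathbf e_3$ from Eq. (9). This coefficient is therefore a trigonometric polynomial of bounded degree in $\theta_n$ and $\varphi_n$. Its term in $e^{i(\varphi_n-\theta_n)}$ has coefficient $T\hat{\mathbf b}_{n-1}(1,0,0)$, with a nonrandom matrix

$$
T=\hat\alpha(-1)\hat\beta(1)\,\mathbf e_2\mathbf e_2^{\mathsf T}+O(A^{-1/2}).
$$

For large $A$, this matrix has a left eigenvector $\mathbf l=\mathbf e_2+O(A^{-1/2})$, with $l_2=1$, whose eigenvalue is bounded away from zero. Define

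$$
a(\mathbf b)=\mathbf l\cdot\hat{\mathbf b}(1,0,0),\qquad a_n=a(\mathbf b_n),\qquad \xi_n=|a_n/a_{n-1}| .
$$

Let $\mathbb E_n$ be the expectation given the pulses up to the $n$th. By Eq. (10), there is an $s_0\in(0,1/3)$ such that

$$
\mathbb E_{n-1}\,\xi_n^{-3s_0}\le C. \tag{15}
$$

In the physical case, only the second row of $T$ is nonzero, and $T_{23}=0$. This has two consequences. First, $a_n=A^{-n}\hat B_2(1,0,0)$ by solenoidality, so $a_0\ne0$. Second, Eq. (15) remains true if the numerator of $\xi_n$ is formed with any other vector $\mathbf l$ having $l_2=1$.

We now combine the two estimates. Put

$$
d_n=\Big\|\frac{\mathbf b_n}{a_n}-\frac{\mathbf v_n}{a(\mathbf v_n)}\Big\|,\qquad z_n=\frac{\|R_n\mathbf b_{n-1}\|}{|a_{n-1}|},\qquad \kappa(\psi)=\langle\alpha(x+\psi)\beta(x)\rangle .
$$

Note that $|a(\mathbf v_n)|=|\hat\beta(1)|$, $\|\mathbf b_n\|\le(C+d_n)|a_n|$, and $L_n\mathbf v_{n-1}=\kappa(\psi_{n-1})\mathbf v_n$. The splitting $S_n=L_n+R_n$ and Eq. (13) give

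$$
d_n\le \frac{Cz_n}{\xi_n},\qquad \big|\xi_n-|\kappa(\psi_{n-1})|\big|\le C(d_{n-1}+z_n),\qquad \mathbb E_{n-1}z_n^2\le C\varepsilon^2(1+d_{n-1})^2 . \tag{16}
$$

Take $0<s\le s_0$, reducing $s_0$ if necessary so that Eq. (10) applies to $\kappa$ with $\mu=3s_0$. We have $\xi^{-s}\le|\kappa|^{-s}+\big|\xi-|\kappa|\big|^s|\xi\kappa|^{-s}$. Hölder's inequality and Eqs. (15) and (16) then yield

$$
\mathbb E_{n-1}\big[(1+\xi_n^{-s})\,d_n^s\big]\le C\varepsilon^s(1+d_{n-1}^s), \tag{17}
$$

$$
\mathbb E_{n-1}\,\xi_n^{-s}\le\overline{|\kappa|^{-s}}+C(\varepsilon^s+d_{n-1}^s). \tag{18}
$$

Consequently, $U_n=|a_n|^{-s}(1+\varepsilon^{-s/2}d_n^s)$ satisfies

$$
\mathbb E_{n-1}U_n\le\Big(\overline{|\kappa|^{-s}}+C\varepsilon^{s/2}\Big)U_{n-1}. \tag{19}
$$

From here on, unmarked symbols refer to the physical evolution with $\eta>0$. For large $A$, Eq. (17) keeps $\mathbb E d_n^{s_0}$ bounded. With Eq. (15), this gives $\mathbb E(\|\mathbf b_i\|/|a_n|)^{s_0}\le C_AC^{n-i}$ for $i\le n$. By Markov's inequality and a sum over $i$, for any given $n$, w.h.p.,

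$$
|a_i|\le\|\mathbf b_i\|\le t_*\,C^{n-i}|a_n|\quad\text{for all }0\le i\le n. \tag{20}
$$

Each pulse begins with pure diffusion for a time $1/4$. Since $\eta^{-\sigma/2}=\varepsilon^{-t_*}$, the definition (12) implies

$$
\|R_n\mathbf b\|_2\le C_A\,\varepsilon^{-t_*}\|\mathbf b\|,\qquad \|S_n\mathbf b\|_\infty\le C_{A,\eta}\|\mathbf b\|, \tag{21}
$$

where the last constant also depends on $\eta$.

We can now prove (I), using the area argument familiar from products of random matrices [11]. Take two solutions $\mathbf b_n$ and $\mathbf b_n'$ in the same flow. Let $\mathcal A_n$ be the area of the parallelogram that they span, in the norm (12). Apply $S_n$ to an orthonormal basis of their plane at time $n-1$. Since $L_n$ has rank one, every surviving term of the exterior product contains $R_n$. Hence Eq. (13) gives $\mathbb E_{n-1}\mathcal A_n\le C\varepsilon\mathcal A_{n-1}$.

Choose a real $c$ with $\|\mathbf b'_{n-1}-c\,\mathbf b_{n-1}\|=\mathcal A_{n-1}/\|\mathbf b_{n-1}\|$. By Eq. (21), $\|\mathbf b_n'-c\,\mathbf b_n\|_\infty\le C_{A,\eta}\mathcal A_{n-1}/|a_{n-1}|$. Normalizing the two fields gives

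$$
\min_\pm\Big\|\frac{\mathbf B'(n)}{B'_{\rm rms}}\pm\frac{\mathbf B(n)}{B_{\rm rms}}\Big\|_\infty\le C_{A,\eta}\frac{\mathcal A_{n-1}\|\mathbf b_n\|_\infty}{|a_{n-1}a_na_n'|}. \tag{22}
$$

Here $\|\mathbf b_n\|_\infty\le C^n\|\mathbf b_0\|_\infty$ and $\mathbb E|a_n|^{-s_0}\le C^n|a_0|^{-s_0}$. By Markov's inequality, except with probability $O(2^{-n})$, the three amplitudes exceed $C^{-n}$ and the distance (22) is at most $(C\varepsilon)^n$.

Extend the phases to negative times, and launch a fixed seed at time $t-j$. The same seed launched one pulse earlier is, at time $t-j$, a bounded random seed with bounded $\mathbb E|a|^{-s_0}$. The preceding bound therefore applies to this pair. If $C\varepsilon\le1/2$, the Borel–Cantelli lemma shows that the normalized fields at time $t$ converge uniformly, up to sign, as $j\to\infty$.

Call the limit $\mathbf F_t$. By Eq. (22), it does not depend on the seed. It is a fixed function of the shifted sequence of phases, so it is stationary and ergodic. Summing the bounds over $j\ge t$ and using the Borel–Cantelli lemma again gives Eq. (5).

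We turn to (II). Fix $p>1$ and $0<\delta<1$. Put $\tau=\min(t,\lfloor t_*\rfloor)$ and $a_*=|a_{t-\tau}|$. We shall show that for large $A$, w.h.p.,

$$
a_*e^{\lambda_p\tau-C\delta t_*}\le\|\mathbf b_t\|_p\le a_*e^{\lambda_p\tau+C\delta t_*}, \tag{23}
$$

with $C$ independent of $\delta$. The amplitude $a_*$ cancels in $\|\mathbf b_t\|_p/\|\mathbf b_t\|_2$, so Eq. (6) follows on renaming $\delta$.

The upper bound requires an estimate of the stretching. Iterating Eq. (9) gives

$$
\|S_t\cdots S_{i+1}\mathbf v\|_p\le\Gamma_i\|\mathbf v\|_\infty,\qquad \Gamma_i^p=\mathbb E_W\Big\langle\prod_{n=i+1}^t|J_n|^p\Big\rangle,
$$

where $J_n$ is evaluated along a noisy trajectory. Since volume is preserved, we may average over the starting point of that trajectory.

Let $\mathbf y$ be its position at the start of pulse $n$. Put $X_n=y_2+\varphi_n$ and $\rho_n^2=A^{-1/2}+\min(1,\max|\mathbf W|)$, using the Brownian path of that pulse. Then

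$$
|J_n|\le\big(|h(y_1+\theta_n)|+C\rho_n\big)\big(|g'(X_n)|+C\rho_n\big).
$$

The first coordinate at the start of the next pulse is $y_2-W_2(1)$. The second factor for pulse $n$ times the first factor for pulse $n+1$ is therefore at most $|h(X_n+\psi_n)g'(X_n)|+C(\rho_n+\rho_{n+1})$.

Now fix the starting point, the Brownian paths, $\theta_{i+1}$, and $\psi_{i+1},\dots,\psi_{t-1}$. The $\varphi_n$ remain independent and uniform, and $\mathbf y$ depends only on the earlier ones. Thus the $X_n$ are *exactly* independent and uniform. Since $M_p$ is bounded below and $\mathbb E_W\rho_n\le CA^{-1/4}$, we obtain

$$
\mathbb E[\Gamma_i^p\,|\,\psi]\le C(1+CA^{-1/4})^{t-i}\prod_{n=i+1}^{t-1}M_p(\psi_n). \tag{24}
$$

As $s\to0$, $\big(\overline{M_p^{s/p}}\big)^{1/s}\to e^{\lambda_p}$. Choosing first $s<1$ small and then $A$ large, we find by Jensen's inequality that

$$
\mathbb E\,\Gamma_i^s\le Ce^{s(\lambda_p+\delta)(t-i)}. \tag{25}
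$$

Let $\tau_+=\min(t,\lceil(1+\delta)t_*\rceil)$ and $n=t-\tau_+$. By Eq. (20), $\|\mathbf b_n\|\le a_*e^{C\delta t_*}$ w.h.p. If $n=0$, the upper bound in Eq. (23) follows at once from Eq. (25). Otherwise, we use the identity

$$
\mathbf b_t=\sum_{i=n+1}^{t}S_t\cdots S_{i+1}L_iR_{i-1}\cdots R_{n+1}\mathbf b_n+\sum_{i=0}^{n}R_t\cdots R_{i+1}L_i\mathbf b_{i-1}, \tag{26}
$$

in which $L_0\mathbf b_{-1}$ stands for $\mathbf b_0$. The first sum collects terms by the earliest $L$ after time $n$. The second equals $R_t\cdots R_{n+1}\mathbf b_n$, expanded by the latest $L$ up to time $n$.

Take $A$ so large that $C\varepsilon\le e^{\lambda_p}$. Equations (13) and (25) and the independence of the pulses bound the conditional $s$th moment of the $L^p$ norm of the first sum by $C\tau_+e^{s(\lambda_p+\delta)\tau_+}\|\mathbf b_n\|^s$. By Markov's inequality, this sum obeys the upper bound in Eq. (23) w.h.p.

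In the second sum, each term contains $j=t-i\ge(1+\delta)t_*$ factors $R$. Their product has norm at most $C^j$ on $L^\infty$. By Eqs. (13) and (21), it takes a given field $\mathbf v$ to one whose mean $L^2$ norm is at most $C_AC^j\varepsilon^{j-t_*}\|\mathbf v\|_\infty$. Interpolate between these bounds, with $\vartheta=\min(1,2/p)$, and use $j-t_*\ge\delta j/2$:

$$
\mathbb E\|R_t\cdots R_{i+1}\mathbf v\|_p\le C_A\big(C\varepsilon^{\vartheta\delta/2}\big)^j\|\mathbf v\|_\infty . \tag{27}
$$

After doubling $C$, Markov's inequality shows that w.h.p. all the terms obey this bound simultaneously. By Eq. (20), the second sum is then at most $C_At_*a_*\sum_{j\ge\tau_+}(C\varepsilon^{\vartheta\delta/2})^j$. This is negligible for large $A$, and the upper bound is proved. Equation (27) is the precise sense in which diffusion erases old structure.

For the lower bound, we test the field against a function that has the sign of the folds and selects the strongest of them. This is the purpose of the modified evolution. Let $q=p/(p-1)$. Choose $H$ and $G$ uniformly close to $|h|^{p-1}\operatorname{sgn}h$ and $|g'|^{p-1}\operatorname{sgn}g'$, so that for all $\psi$

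$$
\tilde\kappa(\psi)\ge e^{-\delta}M_p(\psi),\qquad \langle|H(x+\psi)G(x)|^q\rangle\le e^{\delta}M_p(\psi). \tag{28}
$$

Adding small constants to $H$ and $G$ ensures that $\alpha$ and $\beta$ have nonzero first harmonics. Tildes mark the modified evolution with these $H,G$ and with $\eta=0$. Its constants, written $C_\delta$, depend on $\delta$ but not on $A$.

Put $\tau_-=\min(t-1,\lfloor(1-\delta)t_*\rfloor)$, and now let $n=t-\tau_-\ge1$. Start the modified evolution from $\tilde{\mathbf b}_n=\mathbf b_n$. Without diffusion, a scalar factor is simply carried by the flow, so

$$
\tilde{\mathbf b}_t=\Phi\,S^0_t\cdots S^0_{n+1}\mathbf b_n .
$$

Here $S^0_i$ is the physical operator at $\eta=0$, and $\Phi(\mathbf x)$ is the product of $Q_{n+1},\dots,Q_t$ along the fluid trajectory that ends at $\mathbf x$.

By the remark after Eq. (15), $|a_{n-1}/\tilde a_n|$ is bounded in probability, uniformly in $t$ and $\eta$. So is $\|\mathbf b_n\|/|a_{n-1}|$, by Eqs. (13) and (17). The same is therefore true of $\tilde U_n|a_{n-1}|^s$. Iterate Eq. (19), choosing first $s$ small and then $A$ large. Markov's inequality gives, w.h.p.,

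$$
|\tilde a_t|\ge|a_{n-1}|\,e^{p\lambda_p\tau_--4\delta t_*}. \tag{29}
$$

The independence that led to Eq. (24) also gives $\mathbb E[\|\Phi\|_q^q\,|\,\psi]\le C_\delta e^{\delta\tau_-}\prod_{i=n+1}^{t-1}M_p(\psi_i)$. By the law of large numbers and Markov's inequality, w.h.p.,

$$
\|\Phi\|_q\le e^{(p-1)\lambda_p\tau_-+3\delta t_*}. \tag{30}
$$

It remains to restore diffusion in the last $\tau_-$ pulses. Replacing the operators one at a time, we have

$$
\tilde a(\Phi\mathbf b_t)-\tilde a_t=\sum_{i=n+1}^t\big\langle\boldsymbol\Psi_i\cdot(S_i-S_i^0)\mathbf b_{i-1}\big\rangle,
$$

where $\boldsymbol\Psi_i$ represents the functional $\mathbf b\mapsto\tilde a(\Phi S_t^0\cdots S^0_{i+1}\mathbf b)$. It is a product of at most $2\tau_-+1$ factors, each bounded in $C^1$ by $C_\delta$ and evaluated along one fluid trajectory. The map of one pulse and its inverse have Lipschitz constants at most $CA$. Hence $\|\boldsymbol\Psi_i\|_{C^1}\le(C_\delta A)^{\tau_-}$.

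In each term, change variables to the starting point of pulse $i$. By Eq. (9), the noise moves the end point by at most $CA\max|\mathbf W|$ and changes $J$ by at most $C\max|\mathbf W|$. The term is therefore at most $CA\eta^{1/2}\|\boldsymbol\Psi_i\|_{C^1}\|\mathbf b_{i-1}\|_1$. Since $\eta^{1/2}A^{\tau_-}\le A^{-\delta t_*}$,

$$
|\tilde a(\Phi\mathbf b_t)-\tilde a_t|\le C_A\,(C_\delta A^{-\delta})^{t_*}\|\mathbf b_n\|_1 . \tag{31}
$$

The upper bound already proved, applied at time $n$, and Eq. (20) give $\|\mathbf b_n\|_1\le C^{t_*}|a_{n-1}|$ w.h.p. For large $A$, the error (31) is thus negligible compared with the right side of Eq. (29).

Hölder's inequality, $|\tilde a(\Phi\mathbf b_t)|\le2\|\Phi\|_q\|\mathbf b_t\|_p$, now gives $\|\mathbf b_t\|_p\ge|a_{n-1}|e^{\lambda_p\tau_--8\delta t_*}$ w.h.p. Finally, for small $\eta$, the time $n-1$ exceeds $t-\tau$ by between $0$ and $\delta t_*+1$. Equation (20) then gives $|a_{n-1}|\ge a_*e^{-C\delta t_*}$ w.h.p. This completes the proof of Eq. (23), and of (II).

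Statement (III) follows by the usual large-deviation argument. Chebyshev's inequality gives the upper bound $V\le K_p\,e^{-pZ'(p)t_*}$. For the lower bound, take $p<p_1<p_2$ and put $Y=\ln(B/B_{\rm rms})/t_*$. The regions $Y<Z'(p)$ and $Y>Z'(p_2)$ contribute to $K_{p_1}$ at most

$$
K_p\,e^{(p_1-p)Z'(p)t_*}\qquad\text{and}\qquad K_{p_2}\,e^{-(p_2-p_1)Z'(p_2)t_*}.
$$

Apply (II) to all three orders with sufficient accuracy. By the strict convexity of $Z$, both contributions are exponentially smaller than $K_{p_1}$. Hence $V\ge\frac12K_{p_1}e^{-p_1Z'(p_2)t_*}$ w.h.p. Taking $p_2$ close to $p$ gives Eq. (7).

We can now compare with the lognormal fit of Ref. [3]. A lognormal field has $\ln K_p\propto p(p-2)$, and in particular $K_6=K_4^3$. Since $\lambda_p$ is bounded above, $Z(p)$ grows at most linearly, so it never has this form. Nor does Eq. (7) describe a power tail: the logarithmic slope of its profile is $-p$, which steepens as $B$ increases.

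For $h=g=\sin$, the exponents can be evaluated by hand. With $y=\sin^2\psi$,

$$
4M_2=y+\tfrac12,\qquad 16M_4=y^2+3y+\tfrac38,\qquad 64M_6=y^3+\tfrac{15}2y^2+\tfrac{45}8y+\tfrac5{16}.
$$

Factor these polynomials and use $\overline{\ln(y+r)}=2\ln[(\sqrt r+\sqrt{1+r})/2]$ for $r\ge0$. The result is $Z(4)\simeq0.670$ and $Z(6)\simeq1.48$. In the sense of Eq. (8),

$$
K_4\sim\mathrm{Pr_m}^{0.335/\ln A},\qquad K_6\sim K_4^{2.21}. \tag{32}
$$

A lognormal fitted to the kurtosis therefore overestimates $K_6$ by a power of $\mathrm{Pr_m}$. The exponents depend on both the amplitude and the profile of the flow, so they are not universal, a possibility raised in Ref. [3].

The mode $\mathbf F_t$ is the dynamo counterpart of the strange eigenmode of scalar mixing [12]. It changes with every pulse, and only its statistics are stationary. Statement (I) goes further than stationarity, however: two seeds placed in the same flow develop the same pattern at every point, up to one overall factor.

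Our results have definite limits. They concern the flows (2) at large amplitude, rather than the isotropically forced flows simulated in Ref. [3], so Eq. (32) is not a prediction for those runs. At fixed $A$, the exponents are confined to the narrow intervals (8), but we have not shown that they converge as $\eta\to0$. The weak-field part of the PDF, which corresponds to $p\le1$, and the nonlinear saturated state are not treated here.

---

[1] Ya. B. Zeldovich, A. A. Ruzmaikin, S. A. Molchanov, and D. D. Sokoloff, J. Fluid Mech. **144**, 1 (1984).

[2] M. Chertkov, G. Falkovich, I. Kolokolov, and M. Vergassola, Phys. Rev. Lett. **83**, 4065 (1999).

[3] A. A. Schekochihin, S. C. Cowley, J. L. Maron, and J. C. McWilliams, Phys. Rev. Lett. **92**, 064501 (2004).

[4] A. A. Schekochihin, S. C. Cowley, S. F. Taylor, J. L. Maron, and J. C. McWilliams, Astrophys. J. **612**, 276 (2004); A. Seta, P. J. Bushby, A. Shukurov, and T. S. Wood, arXiv:2003.07997.

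[5] J. M. Finn and E. Ott, Phys. Rev. Lett. **60**, 760 (1988); E. Ott and T. M. Antonsen, Jr., Phys. Rev. A **39**, 3660 (1989); M. Falcioni, G. Paladin, and A. Vulpiani, Europhys. Lett. **10**, 201 (1989). For ensemble moments in renewing flows, see A. D. Gilbert and B. J. Bayly, J. Fluid Mech. **241**, 199 (1992).

[6] K. Rowan, arXiv:2608.20105.

[7] M. Coti Zelati, M. Sorella, and D. Villringer, arXiv:2609.04153; see also arXiv:2603.09861.

[8] M. Hairer, S. Punshon-Smith, T. Rosati, and J. Yi, arXiv:2411.10419; S. Punshon-Smith and T. Rosati, arXiv:2609.01697. For the linearized Navier–Stokes equation, see also Z. Lian, R. Liu, and K. Lu, arXiv:2608.18075.

[9] G. L. Eyink, J. Math. Phys. **50**, 083102 (2009).

[10] B. J. Bayly and S. Childress, Geophys. Astrophys. Fluid Dyn. **44**, 211 (1988).

[11] P. Bougerol and J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators* (Birkhäuser, Boston, 1985).

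[12] R. T. Pierrehumbert, Chaos Solitons Fractals **4**, 1091 (1994).
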